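\documentclass[10pt,reqno]{amsart}
\usepackage[margin=8em]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\setlist[enumerate]{label=(\roman*)}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\bH}{\mathbf H}
\newcommand{\bI}{\mathbf I}
\newcommand{\bL}{\mathbf L}
\newcommand{\bx}{\mathbf x}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
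\newcommand{\sF}{\mathscr F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fA}{\mathfrak A}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\eu}{eu}

\title[Degenerate DAHAs with arbitrary parameters]{Springer correspondence and Langlands classification for degenerate double affine Hecke algebras with arbitrary parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
W. Liu parametrised the simple integrable modules of a degenerate double affine Hecke algebra (dDAHA) by perverse sheaves, under the assumption that the parameters come from a cuspidal local system. We remove this assumption. For every irreducible affine type and all complex parameters, the simple modules of a block correspond to the simple constituents of explicit complexes on a nilpotent cone in characteristic $2$ or $3$, and their weight spaces are the multiplicity spaces. We also prove a Langlands classification: the simple modules are indexed by a point of the closed fundamental alcove together with a tempered module of the parabolic subalgebra attached to that point. For real parameters and weights, the number of simple modules over a point equals the number of irreducible representations of its stabiliser in the affine Weyl group.
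\end{abstract}
\maketitle

\section*{Introduction}

This article classifies the simple integrable modules of (trigonometric) degenerate double affine Hecke algebras for all values of the parameters. The main results are Theorem~\ref{theo:sheaves}, which extends the Springer correspondence of Vasserot~\cite{Va} and Liu~\cite{Liu1} to this generality, and Theorem~\ref{theo:langlands}, a Langlands classification.

\subsection*{Perverse sheaves on $\Z/m$-graded Lie algebras}
Let $W$ be an irreducible affine Weyl group, acting on a Euclidean affine space $E$ with affine root system $R$. Each $W$-invariant function $c:R\to\C$ defines a dDAHA $\bH_c$. Its category $\cO(\bH_c)$ of finitely generated integrable modules is the sum of blocks $\cO_x(\bH_c)$, indexed by the $W$-orbits of points $x\in E_\C$.

Let $\fg$ be a $\Z/m$-graded simple Lie algebra and $\eta$ a non-zero integer. Lusztig and Yun~\cite{LY1,LY3} divided the simple equivariant perverse sheaves on $\fg^{\nil}_{\underline\eta}$ into series, indexed by cuspidal data $\xi$, and attached a dDAHA to each series. Liu~\cite[\S9]{Liu1} proved their conjecture by constructing a bijection
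\[
\Irr\Perv_{G_{\underline0}}(\fg^{\nil}_{\underline\eta})_\xi\xrightarrow{\ \sim\ }\Irr\cO_x(\bH_c).
\]
Here the ratios between the values of $c$ are rational numbers dictated by $\xi$; this restriction is pointed out in~\cite[\S5]{Liu1}. The parameters so obtained lie on countably many lines. The space of all parameters has dimension $2$ in types $\tilde A_1,\tilde B_n,\tilde F_4,\tilde G_2$, and dimension $3$ in type $\tilde C_n$.

\subsection*{Arbitrary parameters}
Now let $c$ and $x$ be arbitrary. Changing signs, which does not change the algebra, we may assume $\re c\le0$. Consider the finite sets
\[
R_x=\{\beta\in R\;;\;\beta(x)=0\},\qquad \Omega=\{\gamma\in R\;;\;\gamma(x)=c_\gamma\}.
\]
In characteristic $3$ for $\tilde G_2$, and in characteristic $2$ otherwise, there is a reductive group $G$ with root system $R_x$ and a representation $V$ of $G$ whose non-zero weights are given by $\Omega$. The points $\lambda_A$ of the orbit $Wx$ are indexed by certain alcoves $A$. Each of them determines a subspace $V_A\subset V$ stable under a Borel subgroup $B$. Let $\bI_A$ be the direct image of the constant sheaf under $G\times^BV_A\to V$, and let $\Irr\Perv_G(V^{\nil})_0$ be the set of simple constituents of the $\bI_A$.

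\begin{theoA}[= Theorem~\ref{theo:sheaves}]
For every type, every $c$ and every $x$, there is a bijection
\[
\Irr\Perv_G(V^{\nil})_0\xrightarrow{\ \sim\ }\Irr\cO_x(\bH_c),\qquad \sF\mapsto\bL_\sF .
\]
The generalised $\lambda_A$-weight space of $\bL_\sF$ is the multiplicity space of $\sF$ in $\bI_A$.
\end{theoA}

\subsection*{Langlands classification}
The cone $V^{\nil}$ can have infinitely many orbits (Remark~\ref{rema:infinite}), and we do not list these sheaves in terms of orbits and local systems. We give instead a second, explicit parametrisation. Let $A_0$ be the fundamental alcove. The stabiliser $W_\nu$ of a point $\nu\in\bar A_0$ is finite, and it defines a graded affine Hecke subalgebra $\bH_\nu\subset\bH_c$. We call a simple $\bH_\nu$-module \emph{tempered at $\nu$} if, for each of its weights $\lambda$, the point of $\bar A_0$ nearest to $\re\lambda$ is $\nu$.

\begin{theoB}[= Theorem~\ref{theo:langlands}]
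Let $c$ be arbitrary. If $\sigma$ is tempered at $\nu$, then $\bH_c\otimes_{\bH_\nu}\sigma$ has a unique simple quotient $\bL(\nu,\sigma)$. The map $(\nu,\sigma)\mapsto\bL(\nu,\sigma)$ is a bijection onto $\Irr\cO(\bH_c)$.
\end{theoB}

Every block is equivalent to one for which $c$ and $x$ are real (Corollary~\ref{coro:real}). In that case a theorem of Solleveld counts the tempered modules, and the answer does not depend on $c$.

\begin{theoC}[= Theorem~\ref{theo:count}]
Let $c$ be real and $\nu\in\bar A_0$. Exactly $\#\Irr W_\nu$ of the modules $\bL(\nu,\sigma)$ have real weights. The corresponding representations $\sigma|_{W_\nu}$ form a basis of the rational representation ring of $W_\nu$.
\end{theoC}

Theorems B and C also add to what is known for the parameters of~\cite{Liu1}. Proposition~\ref{prop:compare} computes the point $\nu$ of Liu's module $\bL_{z,\chi}$ from an $\mathfrak{sl}_2$-triple through $z$.

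\subsection*{Related works}
Vasserot~\cite{Va} treated DAHAs with equal parameters, and Suzuki~\cite{Su} treated the dDAHA of $\mathfrak{gl}_n$ algebraically. The new content of Theorem A lies in unequal parameters. For a non-principal $\xi$, it classifies the same modules as~\cite{Liu1}, but by means of a different variety.

For \emph{affine} Hecke algebras, arbitrary parameters were reached geometrically by Kato~\cite{Ka} in type $C$, and by Antor~\cite{An1,An2} in the two-parameter types. The idea of separating long and short roots through the reducibility of the adjoint representation in small characteristic is taken from~\cite{An1}; it goes back to Kato in type $C$. These works do not concern double affine algebras.

Passing to a completed algebra with one idempotent per weight is a method of Lusztig~\cite{Lu}, developed for dDAHAs in~\cite{Liu2}. The comparison of such an algebra with a convolution algebra follows the pattern of~\cite{VV,Sa,We}; see also~\cite{Cr}. We give the proofs in the form that we need.

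Theorem B is an affine counterpart of Evens' classification~\cite{Ev} for graded affine Hecke algebras. Langlands' lemma is classically read as a nearest point projection onto the dominant chamber, and we replace that chamber by the alcove. Theorem C has the shape of the extended quotients of~\cite{ABPS,So2}.

\subsection*{Organisation of the article}
In \S\ref{sec:daha} we recall dDAHAs. In \S\ref{sec:model} we construct $(G,V)$ and the complexes $\bI_A$. In \S\ref{sec:completion} we describe a block by an algebra of operators, which is identified with an extension algebra in \S\ref{sec:convolution}. Theorem A is deduced in \S\ref{sec:simple}. Theorems B and C are proven in \S\ref{sec:langlands}. In \S\ref{sec:compare} we return to $\Z/m$-graded Lie algebras, and \S\ref{sec:example} contains an example.

\section*{Convention and notation}
Algebras and modules are over $\C$. Varieties are over a field $\mathbf k$, which is $\C$ or $\bar{\mathbf F}_p$. We use $\bar\Q_\ell$-sheaves with $\ell$ invertible in $\mathbf k$, identify $\bar\Q_\ell$ with $\C$ and ignore Tate twists. Equivariant cohomology and Borel--Moore homology are written $H^*_G$ and $H_*^G$. The Euler class $\eu(N)$ of a representation $N$ of a torus is the product of its weights.

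\section{Degenerate double affine Hecke algebras}\label{sec:daha}

This section fixes notation and recalls standard facts, for which we refer to~\cite{Ch,Lu}.

\subsection{The algebra}
Let $\fa$ be a Euclidean vector space and $R_0\subset\fa^*$ an irreducible reduced root system. Write $E$ for $\fa$ regarded as an affine space, and put $E_\C=E+i\fa$. The affine roots are the functions in $R=R_0+\Z$. The gradient of $\alpha\in R$ is denoted by $\bar\alpha$, and its coroot by $\alpha^\vee\in\fa$. The reflections $s_\alpha$ generate $W$. Fix an alcove $A_0$, with base $\Delta$. We write $\alpha(A)>0$ if $\alpha$ is positive on the alcove $A$.

Let $S=\C[E_\C]$, with fraction field $\cK$. Given a $W$-invariant function $c:R\to\C$, the algebra $\bH=\bH_c$ is generated by $S$ and a copy $\{t_w\}$ of the group $W$, subject to
\[
t_{s_\alpha}f-s_\alpha(f)\,t_{s_\alpha}=c_\alpha\frac{f-s_\alpha(f)}{\alpha}\qquad(\alpha\in\Delta,\ f\in S).
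\]
The $t_w$ form a basis of $\bH$ as a right $S$-module. The polynomial representation embeds $\bH$ in $\cK\rtimes W$, with
\begin{equation}\label{eq:pol}
t_{s_\alpha}-1=\frac{\alpha-c_\alpha}{\alpha}\,(s_\alpha-1).
\end{equation}
In terms of the Bruhat order, we have
\begin{equation}\label{eq:tri}
ft_w\in t_w\,w^{-1}(f)+\sum_{w'<w}t_{w'}S,\qquad t_w\in w\cK^\times+\sum_{w'<w}w'\cK .
\end{equation}

\subsection{Other normalisations}\label{subsec:normal}
Every irreducible affine Weyl group arises as above~\cite[VI, \S2.5]{Bo}. The defining relation is unchanged when $\alpha$ and $c_\alpha$ are multiplied by the same positive number. Hence the dDAHAs of twisted and non-reduced affine root systems are among the $\bH_c$. This includes the algebras of~\cite{Liu1}, once $\delta=1$ and $u$ is specialised to a scalar.

Replacing $t_{s_\alpha}$ by $-t_{s_\alpha}$ for the simple roots in one $W$-orbit changes the sign of $c$ on that orbit and fixes $S$. It is therefore no restriction to assume $\re c\le0$. We do so whenever the representation $V$ is involved.

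\subsection{The category $\cO$}
An $\bH$-module $M$ is \emph{integrable} if $S$ acts locally finitely. It is then the sum of its generalised weight spaces $M_\lambda$, for $\lambda\in E_\C$. The finitely generated integrable modules form the category $\cO(\bH)$. Stabilisers in $W$ are finite, so by~\eqref{eq:tri} these modules have finite-dimensional weight spaces. Also by~\eqref{eq:tri}, $\cO(\bH)$ is the direct sum of the subcategories $\cO_x(\bH)$ of modules with weights in an orbit $Wx$.

Fix $x\in E_\C$, and define $R_x$ and $\Omega$ as in the introduction. The stabiliser $W_x$ is the Weyl group of the finite root system $R_x$. It fixes $\re x$ and preserves $\Omega$. Put
\[
R_x^+=\{\beta\in R_x\;;\;\beta(A_0)>0\},\qquad \fA^+=\{A\text{ alcove}\;;\;\beta(A)>0\text{ for all }\beta\in R_x^+\}.
\]
For $A\in\fA^+$, define $w_A\in W$ by $w_AA=A_0$, and put $\lambda_A=w_Ax$. Then $W=\bigsqcup_{A\in\fA^+}w_AW_x$, so $A\mapsto\lambda_A$ is a bijection from $\fA^+$ to $Wx$.

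By a \emph{wall} of $A$ we mean a root $\gamma\in w_A^{-1}\Delta$; it is positive on $A$. If a wall $\gamma$ is not in $R_x$, then $s_\gamma A\in\fA^+$ and $w_{s_\gamma A}=w_As_\gamma$. If it is in $R_x$, then it is a simple root of $R_x^+$.

\section{The representation $V$ and the Lusztig sheaves}\label{sec:model}

We assume $\re c\le0$. We construct the pair $(G,V)$ which replaces $(G_{\underline0},\fg_{\underline\eta})$, and then the analogues of the spirals.

\subsection{Models}
\begin{defi}
A \emph{model} for $(c,x)$ consists of the following data.
\begin{enumerate}
\item A connected reductive group $G$ over $\mathbf k$ with a maximal torus $T$, and an identification $X_*(T)\otimes\R=\fa$ under which the roots and coroots are the $\bar\beta$ and $\beta^\vee$ for $\beta\in R_x$.
\item A finite-dimensional representation $V=\bigoplus_{r\le0}V^r$ of $G$, graded by real numbers. The non-zero weights of $V^r$ are the $\bar\gamma$ for $\gamma\in\Omega$ with $\re c_\gamma=r$, each with multiplicity one.
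\end{enumerate}
\end{defi}

Two elements $\gamma,\gamma'\in\Omega$ with the same gradient differ by the integer $c_\gamma-c_{\gamma'}$. They therefore coincide if $\re c_\gamma=\re c_{\gamma'}$. Thus each $\gamma\in\Omega$ labels its own weight line $V_\gamma\subset V$.

\begin{prop}\label{prop:model}
Put $p=3$ if $R_0$ is of type $G_2$, and $p=2$ otherwise. Every pair $(c,x)$ with $\re c\le0$ has a model over $\bar{\mathbf F}_p$.
\end{prop}
\begin{proof}
Let $\mathbf G\supset T$ be the simply connected group over $\bar{\mathbf F}_p$ with root system $R_0$, and let $\fg$ be its Lie algebra. The gradients of $R_x$ form the closed subsystem $\{a\in R_0\;;\;a(x)\in\Z\}$. Let $G\supset T$ be the connected reductive subgroup with this root system.

If $R_0$ has two root lengths, then $\fg$ has a $\mathbf G$-submodule $\fg_s$ whose non-zero weights are exactly the short roots (Hogeweij and Hiss, see~\cite[\S1]{An1}). Otherwise put $\fg_s=0$. In each of $\fg_s$ and $\fg/\fg_s$, the non-zero weights have a common length and multiplicity one.

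Let $\omega\subset\Omega$ be a $W_x$-orbit and $\gamma\in\omega$. Let $V(\omega)$ be the composition factor of the $G$-module $\fg_s\oplus\fg/\fg_s$ in which $\bar\gamma$ occurs. All its non-zero weights have the same length as its highest weight. They also lie in the convex hull of the $W_x$-orbit of the highest weight, so they belong to that orbit. Hence the non-zero weights of $V(\omega)$ are the gradients of the elements of $\omega$. Take for $V^r$ the sum of the $V(\omega)$ with $\re c|_\omega=r$.
\end{proof}

From now on we fix any model. Let $B\supset T$ be the Borel subgroup corresponding to $R_x^+$. Let $V^{\nil}$ be the cone of vectors whose orbit closure contains $0$.

\subsection{Lusztig sheaves}
For $y\in E$, put
\[
V_y=\bigoplus_{\gamma\in\Omega,\ \gamma(y)>0}V_\gamma .
\]
This subspace depends only on the facet of $y$. We write $V_A$ when the facet is an alcove $A$. Note that $uV_A=V_{uA}$ for $u\in W_x$.

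\begin{lemm}\label{lemm:stable}
The subspace $V_y$ lies in $V^{\nil}$. It is $B$-stable if $\beta(y)\ge0$ for all $\beta\in R_x^+$.
\end{lemm}
\begin{proof}
Put $\mu=y-\re x\in\fa$. For $\gamma\in\Omega$ we have $\gamma(y)=\re c_\gamma+\bar\gamma(\mu)$. Hence $V_y$ is the sum over $r$ of the weight spaces $(V^r)_\chi$ with $\chi(\mu)>-r$. The zero weight does not meet this condition, since $r\le0$. All weights of $V_y$ are positive on $\mu$, hence on some cocharacter, which gives the first claim. The second follows from $\bar\beta(\mu)=\beta(y)$ for $\beta\in R_x$.
\end{proof}

For $A\in\fA^+$, consider
\[
\pi_A:\cT_A=G\times^BV_A\to V,\qquad \bI_A=\pi_{A*}\C .
\]
The variety $\cT_A$ is smooth and $\pi_A$ is proper, with image in $V^{\nil}$. By the decomposition theorem,
\begin{equation}\label{eq:decomp}
\bI_A\cong\bigoplus_{\sF}[\bI_A:\sF]\otimes\sF,\qquad[\bI_A:\sF]=\bigoplus_k\Hom(\sF,{}^p\!\mathscr H^k\bI_A)[-k],
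\end{equation}
where $\sF$ runs over the simple equivariant perverse sheaves. Let $\Irr\Perv_G(V^{\nil})_0$ be the set of those $\sF$ which occur for some $A$. It is finite, because there are only finitely many subspaces $V_A$. The \emph{extension algebra} is
\[
\cH=\bigoplus_{A,A'\in\fA^+}\Ext^*_G(\bI_{A'},\bI_A).
\]

\begin{rema}
For an inner grading given by a cocharacter $\lambda_0$ and for $\eta<0$, the pair $(G_{\underline0},\fg_{\underline\eta})$ is a model over $\C$ for $c=\eta/m$ and $x=\lambda_0/m$. The $V_A$ are then the degree $\eta$ parts of the minimal spirals, and we recover the principal series of~\cite{Liu1}.
\end{rema}

\begin{rema}\label{rema:infinite}
Let $R_0=\{\pm a\}$ and $a(x)=-4/3$. Let $c=-4/3$ on $\pm a+2\Z$ and $c=-1/3$ on $\pm a+1+2\Z$. Then $R_x=\emptyset$ and $\Omega=\{a,a+1\}$. So $G=T$ acts by scalars on $V=V^{\nil}=\mathbf k^2$, with infinitely many orbits.
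\end{rema}

\section{Completion of the dDAHA}\label{sec:completion}

We show that the block $\cO_x(\bH)$ is governed by an algebra which depends only on $R_x$ and $\Omega$. In this section $c$ is arbitrary.

\subsection{The algebra $\cA$}
Let $P=\C[\fa_\C]$, with maximal ideal $\mathfrak m$ at $0$, and let $\hat P$ be its $\mathfrak m$-adic completion. Let $K$ and $\hat K$ be their fraction fields. Put $Z=P^{W_x}$, with augmentation ideal $Z_+$ and completion $\hat Z$, so that $\hat P=\hat Z\otimes_ZP$. For any two alcoves $A,A'$, define
\[
\theta(A,A')=\prod_{\substack{\gamma\in\Omega\\ \gamma(A)>0>\gamma(A')}}\bar\gamma\ \cdot\prod_{\substack{\beta\in R_x\\ \beta(A)>0>\beta(A')}}\bar\beta^{-1}\ \in K^\times .
\]
We have $u(\theta(A,A'))=\theta(uA,uA')$ for $u\in W_x$.

Write $\Mat(-)$ for finitely supported matrices indexed by $\fA^+$. Let $e_{A,A'}$ be the matrix units and put $e_A=e_{A,A}$. For a wall $\gamma$ of $A\in\fA^+$, put
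\[
\tau_{A,\gamma}=\begin{cases}\theta(A,s_\gamma A)\,e_{A,s_\gamma A}&\text{if }\gamma\notin R_x,\\ \theta(A,s_\gamma A)(1-s_\gamma)\,e_A&\text{if }\gamma\in R_x.\end{cases}
\]
Let $\cA\subset\Mat(K\rtimes W_x)$ be the subalgebra generated by the $Pe_A$ and the $\tau_{A,\gamma}$. An $\cA$-module $M$ is \emph{smooth} if $M=\bigoplus_Ae_AM$ and every vector of $e_AM$ is killed by a power of $\mathfrak m$.

\subsection{Comparison of modules}
\begin{prop}\label{prop:completion}
The category of integrable $\bH$-modules with weights in $Wx$ is isomorphic to the category of smooth $\cA$-modules, in such a way that $M_{\lambda_A}=e_AM$.
\end{prop}
\begin{proof}
\emph{Step 1.} Embed $\cK$ in $\hat K$ by $f\mapsto f(x+\cdot)$. For $h\in\cK\rtimes W$, define $h_{A,A'}\in\cK\rtimes W_x$ by $hw_{A'}=\sum_Aw_Ah_{A,A'}$. Then $\Phi(h)=(h_{A,A'})$ is a ring homomorphism into the matrices over $\hat K\rtimes W_x$ whose rows and columns are finitely supported. Let $\hat\cA\subset\Mat(\hat K\rtimes W_x)$ be generated by the $\hat Pe_A$ and the $e_A\Phi(\bH)e_{A'}$.

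For $f\in S$ we have $e_A\Phi(f)=w_A^{-1}(f)e_A$. For $\alpha\in\Delta$ and $\gamma=w_A^{-1}\alpha$, formula~\eqref{eq:pol} gives
\[
w_A^{-1}(t_{s_\alpha}-1)=\frac{\gamma-c_\gamma}{\gamma}\,(s_\gamma-1)\,w_A^{-1}.
\]
In $\hat P$, the element $\gamma$ equals $\bar\gamma$ if $\gamma\in R_x$ and is a unit otherwise. Likewise $\gamma-c_\gamma$ equals $\bar\gamma$ if $\gamma\in\Omega$ and is a unit otherwise. So the fraction lies in $\hat P^\times\theta(A,s_\gamma A)$, and
\[
e_A\Phi(t_{s_\alpha})\in\hat P^\times\tau_{A,\gamma}+\hat Pe_A .
\]
Thus $\hat\cA$ is generated by the $\hat Pe_A$ and the $\tau_{A,\gamma}$. Since $\hat Z$ is central and flat over $Z$, we get $\hat\cA=\hat Z\otimes_Z\cA$. The algebras $\cA$ and $\hat\cA$ therefore have the same smooth modules.

\emph{Step 2.} A smooth $\hat\cA$-module $M$ is an $\bH$-module through $\Phi$. The algebra $S$ acts locally finitely on $e_AM$, with the single weight $\lambda_A$.

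\emph{Step 3.} Conversely, let $M$ be integrable with weights in $Wx$. The map $f\mapsto w_A^{-1}(f)$ identifies the completion of $S$ at $\lambda_A$ with $\hat P$, so $\hat P$ acts on $M_{\lambda_A}$. For $g\in\hat P$, let $ge_A$ act on $M$ as the projection to $M_{\lambda_A}$ followed by $g$. We must show that these operators, together with those of $\bH$, satisfy the relations of $\hat\cA$.

Fix $A'\in\fA^+$ and $v\in M_{\lambda_{A'}}$. The elements $\Phi(w)e_{A'}$, for $w\in W$, are a right $\hat K$-basis of the column $A'$. By~\eqref{eq:tri}, the sum
\[
U=\bigoplus_{w\in W}\Phi(t_w)e_{A'}\hat P
\]
is direct, and $U\cong\bH\otimes_S\hat P$. So there is an $\bH$-linear map $\ev:U\to M$ with $\ev(\Phi(h)e_{A'}g)=hgv$. We claim that left multiplication by $ge_A$ preserves $U$ and commutes with $\ev$.

Let $U_n\subset U$ be the part with $\ell(w)\le n$. It is stable under $\Phi(S)$. For a suitable non-zero $q\in\hat P$, it is contained in
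\[
N=\bigoplus_{\ell(w)\le n}\Phi(w)e_{A'}\,q^{-1}\hat P .
\]
By the Chinese remainder theorem, we can choose $f_j\in S$ which tend to $g$ in the completion at $\lambda_A$, and to $0$ in the completions at the other points $w\lambda_{A'}$ with $\ell(w)\le n$. Left multiplication by $\Phi(f_j)$ on $N$ then converges $\mathfrak m$-adically to left multiplication by $ge_A$. By the Artin--Rees lemma, $U_n$ is closed in $N$ and the induced topology is its $\mathfrak m$-adic topology. The map $\ev$ is continuous on $U_n$ for the discrete topology of $M$. Hence, for $b\in U_n$, we have $ge_Ab\in U_n$ and
\[
\ev(ge_Ab)=\lim_jf_j\ev(b)=ge_A\ev(b).
\]
This proves the claim.

It follows that a non-commutative polynomial $F$ in the $ge_A$ and the elements of $\bH$ sends $v$ to $\ev(Fe_{A'})$. If $F$ vanishes as a matrix, it therefore vanishes on $M$. Thus $M$ is a smooth $\hat\cA$-module. The constructions of Steps 2 and 3 are mutually inverse and preserve morphisms.
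\end{proof}

\begin{coro}\label{coro:real}
For every $(c,x)$ there are real $c'$ and $x'$ and an equivalence $\cO_x(\bH_c)\cong\cO_{x'}(\bH_{c'})$ which takes $wx$-weight spaces to $wx'$-weight spaces.
\end{coro}
\begin{proof}
Choose $b\in\R$ such that the map $\varphi=\re+b\im$ kills none of the countably many non-zero numbers of the form $\alpha(x)$ or $\alpha(x)-c_\alpha$. Put $x'=\re x+b\im x$ and $c'=\varphi\circ c$. Since $\alpha(x')=\varphi(\alpha(x))$, the pairs $(c,x)$ and $(c',x')$ have the same sets $R_x$ and $\Omega$, hence the same algebra $\cA$.
\end{proof}

\section{Convolution algebra}\label{sec:convolution}

We return to the assumptions of \S\ref{sec:model} and prove that $\cH\cong\cA$.

\subsection{Polynomial action}
We have $H^*_G(V,\bI_A)=H^*_G(\cT_A)=H^*_T(V_A)=P$ and $H^*_G(\mathrm{pt})=Z$. The functor $H^*_G(V,-)$ thus gives a $Z$-linear representation $\rho$ of $\cH$ on $\bigoplus_AP$.

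We use the usual description of $\rho$ by convolution (\cite[\S8.6]{CG}; see~\cite{VV} for the equivariant setting and~\cite[\S3]{An1} for characteristic $p$). There is an isomorphism
\[
\Ext^*_G(\bI_{A'},\bI_A)\cong H^G_*(\cT_A\times_V\cT_{A'}),
\]
under which a class $z$ acts by $f\mapsto q_{1*}(q_2^*f\cap z)$. Here $q_1,q_2$ are the two projections. Now $\cT_A\times_V\cT_{A'}=G\times^B\cZ$, where
\[
\cZ=\{(v,gB)\in V_A\times G/B\;;\;v\in gV_{A'}\}.
\]
So the extension space is $H^T_*(\cZ)$. The action of $P=H^*_T(\mathrm{pt})$ on it corresponds under $\rho$ to multiplication on the left.

For $u\in W_x$, the part $\cZ_u$ of $\cZ$ over the cell $BuB/B$ is a vector bundle with fibre $V_A\cap V_{uA'}$. These pieces form an affine paving. Hence the classes $z_u=[\bar\cZ_u]$ are a $P$-basis of $H_*^T(\cZ)$.

\begin{lemm}\label{lemm:leading}
We have
\[
\rho(z_u)\in\Big(\theta(A,uA')\,u+\sum_{u'<u}Ku'\Big)e_{A,A'},
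\]
where $<$ is the Bruhat order of $W_x$. Consequently $\rho$ embeds $\cH$ in $\Mat(K\rtimes W_x)$. Its image contains $\cA$.
\end{lemm}
\begin{proof}
As $V_A$ has no zero weight, the $T$-fixed points of $\cZ$ are the points $o_u=(0,uB)$. By the localisation theorem, their classes form a basis of $K\otimes_PH^T_*(\cZ)$. The class $[o_u]$ acts by $f\mapsto\eu(V_A)\,u(f)$.

The variety $\bar\cZ_u$ contains only points $o_{u'}$ with $u'\le u$, and it is smooth at $o_u$. The coefficient of $[o_u]$ in $z_u$ is thus the inverse of the Euler class of the tangent space. That Euler class is
\[
\eu(V_A\cap V_{uA'})\prod_{\beta\in R_x,\ \beta(A)>0>\beta(uA')}\bar\beta .
\]
This gives the formula. Injectivity follows from triangularity, because distinct elements of $W_x$ are linearly independent over $K$ as operators on $P$.

For $A'=A$ we have $\rho(z_1)=e_A$, so the image contains $Pe_A$. Let $\gamma$ be a wall of $A$. If $\gamma\notin R_x$, take $A'=s_\gamma A$; then $\rho(z_1)=\tau_{A,\gamma}$. If $\gamma\in R_x$, take $A'=A$, and let $y$ be a general point of the face $\bar A\cap\gamma^{-1}(0)$. Then $V_A\cap V_{s_\gamma A}=V_y$, which is $B$-stable by Lemma~\ref{lemm:stable}. So $\bar\cZ_{s_\gamma}=V_y\times\mathbf P^1$. The tangent weights of $\mathbf P^1$ are $-\bar\gamma$ at $B$ and $\bar\gamma$ at $s_\gamma B$. Hence
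\[
\rho(z_{s_\gamma})=\eu(V_A/V_y)\,\bar\gamma^{-1}(s_\gamma-1)e_A=-\tau_{A,\gamma}.\qedhere
\]
\end{proof}

\subsection{Galleries}
In this subsection $\ell$ is the length function of $W_x$.

\begin{lemm}\label{lemm:gallery}
For $A,A'\in\fA^+$ and $u\in W_x$, the algebra $\cA$ contains an element
\[
b(A,A',u)\in\Big(\pm\theta(A,uA')\,u+\sum_{\ell(u')<\ell(u)}Ku'\Big)e_{A,A'} .
\]
\end{lemm}
\begin{proof}
We argue by induction on the number of root hyperplanes separating $A$ from $uA'$. If there are none, then $u=1$ and $A=A'$, and we take $e_A$. Otherwise some wall $\gamma$ of $A$ is negative on $uA'$. The alcove $s_\gamma A$ is then closer to $uA'$, and
\begin{equation}\label{eq:mult}
\theta(A,uA')=\theta(A,s_\gamma A)\,\theta(s_\gamma A,uA').
\end{equation}
If $\gamma\notin R_x$, take $\tau_{A,\gamma}\,b(s_\gamma A,A',u)$.

If $\gamma\in R_x$, then $s_\gamma$ is a simple reflection of $W_x$, and $\ell(s_\gamma u)=\ell(u)-1$ because $\gamma(uA')<0$. The pair $(A,s_\gamma uA')$ is the reflection of $(s_\gamma A,uA')$, so the induction hypothesis applies to it. Take $\tau_{A,\gamma}\,b(A,A',s_\gamma u)$. Its only term of length at least $\ell(u)$ is
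\[
\pm\,\theta(A,s_\gamma A)\;s_\gamma\big(\theta(A,s_\gamma uA')\big)\,u,
\]
which equals $\pm\theta(A,uA')u$ by~\eqref{eq:mult}.
\end{proof}

\begin{theo}\label{theo:iso}
The map $\rho$ is an isomorphism $\cH\cong\cA$.
\end{theo}
\begin{proof}
By Lemma~\ref{lemm:leading} we can write $b(A,A',u)=\sum_{u'}f_{u'}\rho(z_{u'})$ with $f_{u'}\in P$. Let $u'$ have maximal length among the elements with $f_{u'}\ne0$. The coefficient of $u'$ on the right-hand side is $f_{u'}\theta(A,u'A')\ne0$. Comparing with Lemma~\ref{lemm:gallery}, we find that $f_u=\pm1$, and that $f_{u'}=0$ whenever $u'\ne u$ and $\ell(u')\ge\ell(u)$. The transition matrix is therefore triangular with diagonal entries $\pm1$. So every $\rho(z_u)$ lies in $\cA$.
\end{proof}

\section{Simple modules}\label{sec:simple}

\begin{theo}\label{theo:sheaves}
Let $c$ be any parameter function with $\re c\le0$, let $x\in E_\C$, and let $(G,V)$ be a model, for instance that of Proposition~\ref{prop:model}.
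\begin{enumerate}
\item The block $\cO_x(\bH_c)$ is equivalent to the category of finitely generated smooth $\cH$-modules.
\item For $\sF\in\Irr\Perv_G(V^{\nil})_0$, the space $\bL_\sF=\bigoplus_{A\in\fA^+}[\bI_A:\sF]$ is a simple $\bH_c$-module, with $(\bL_\sF)_{\lambda_A}=[\bI_A:\sF]$.
\item The map $\sF\mapsto\bL_\sF$ is a bijection $\Irr\Perv_G(V^{\nil})_0\to\Irr\cO_x(\bH_c)$.
\end{enumerate}
\end{theo}
\begin{proof}
Assertion (i) follows from Proposition~\ref{prop:completion} and Theorem~\ref{theo:iso}. For the rest we adapt the argument of~\cite[8.6.12]{CG}. By~\eqref{eq:decomp},
\[
\cH=\bigoplus_{A,A',\sF,\sF'}\ \bigoplus_{k\ge0}\Hom_\C([\bI_{A'}:\sF'],[\bI_A:\sF])\otimes\Ext^k_G(\sF',\sF).
\]
The terms with $k>0$ form an ideal $\mathcal N$, which contains $Z_+\cH$. There are finitely many sheaves $\sF$, and each $\Ext_G^*(\sF',\sF)$ is a finitely generated graded $Z$-module. Hence a power of $\mathcal N$ lies in $Z_+\cH$.

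In a simple smooth module, the vectors killed by the central ideal $Z_+$ form a non-zero submodule. So $Z_+$ acts by zero, and then so does $\mathcal N$. Conversely, a module $M=\bigoplus_Ae_AM$ killed by $\mathcal N$ is smooth. Finally
\[
\cH/\mathcal N=\bigoplus_{\sF}\ \bigoplus_{A,A'}\Hom_\C([\bI_{A'}:\sF],[\bI_A:\sF])
\]
is a direct sum of algebras of finitely supported matrices, one for each $\sF$. Its simple modules are the $\bL_\sF$, and they are pairwise non-isomorphic. The weight spaces are given by Proposition~\ref{prop:completion}.
\end{proof}

In particular a block has finitely many simple modules. A finite set of weights meets all of them, and weight spaces are finite-dimensional, so every object of $\cO_x(\bH_c)$ has finite length.

\section{Langlands classification}\label{sec:langlands}

In this section $c$ is again arbitrary.

\subsection{Projection onto the alcove}
For $\lambda\in E_\C$, let $\pr(\lambda)$ be the point of $\bar A_0$ nearest to $\re\lambda$, and put $d(\lambda)=|\re\lambda-\pr(\lambda)|$. For $\nu\in\bar A_0$, let $J_\nu=\{\alpha\in\Delta\;;\;\alpha(\nu)=0\}$. The reflections in $J_\nu$ generate $W_\nu$. Let $W^\nu$ be the set of shortest representatives for $W/W_\nu$.

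\begin{lemm}\label{lemm:convex}
Let $\nu\in\bar A_0$ and $\lambda\in E_\C$.
\begin{enumerate}
\item We have $\pr(\lambda)=\nu$ if and only if $\re\lambda\in\nu-\sum_{\alpha\in J_\nu}\R_{\ge0}\,\alpha^\vee$.
\item If $\pr(\lambda)=\nu$ and $w\in W^\nu\setminus\{1\}$, then $d(w\lambda)>d(\lambda)$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $D=\{y\in E\;;\;\alpha(y)\ge0\text{ for }\alpha\in J_\nu\}$. The convex sets $D$ and $\bar A_0$ agree near $\nu$. So $\pr(\lambda)=\nu$ exactly when $\nu$ is the point of $D$ nearest to $\re\lambda$. This means that $\re\lambda-\nu$ lies in the outer normal cone of $D$ at $\nu$, whence (i).

For $w\in W^\nu$ and $\alpha\in J_\nu$, the root $w\alpha$ is positive on $A_0$. Thus $w^{-1}\bar A_0\subset D$, and
\[
d(w\lambda)=\operatorname{dist}(\re\lambda,w^{-1}\bar A_0)\ge\operatorname{dist}(\re\lambda,D)=d(\lambda).
\]
The nearest point of $D$ is unique, so equality forces $\nu\in w^{-1}\bar A_0$. As $\bar A_0$ is a fundamental domain, we then have $w\nu=\nu$, hence $w=1$.
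\end{proof}

\subsection{Standard modules}
Let $\bH_\nu=\bigoplus_{w\in W_\nu}t_wS$. This algebra is finite over its central subalgebra $S^{W_\nu}$. A simple $\bH_\nu$-module is therefore finite-dimensional, and its weights lie in one $W_\nu$-orbit.

\begin{defi}
A \emph{Langlands datum} is a pair $(\nu,\sigma)$, where $\nu\in\bar A_0$ and $\sigma$ is an isomorphism class of simple $\bH_\nu$-modules all of whose weights $\lambda$ satisfy $\pr(\lambda)=\nu$. Its \emph{standard module} is $X(\nu,\sigma)=\bH\otimes_{\bH_\nu}\sigma$.
\end{defi}

Since $W_\nu$ fixes $\nu$, the number $d(\lambda)=|\re\lambda-\nu|$ is the same for all weights $\lambda$ of $\sigma$. We denote it by $d(\sigma)$.

\begin{theo}\label{theo:langlands}
Let $c$ be any parameter function.
\begin{enumerate}
\item Each $X(\nu,\sigma)$ lies in $\cO(\bH_c)$ and has a unique simple quotient $\bL(\nu,\sigma)$.
\item The minimum of $d$ on the weights of $\bL(\nu,\sigma)$ is $d(\sigma)$. The sum of the weight spaces at which it is attained is an $\bH_\nu$-submodule isomorphic to $\sigma$.
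\item The map $(\nu,\sigma)\mapsto\bL(\nu,\sigma)$ is a bijection from the set of Langlands data to $\Irr\cO(\bH_c)$.
\item The classes of the standard modules form a basis of the Grothendieck group of $\cO(\bH_c)$.
\end{enumerate}
\end{theo}
\begin{proof}
Write $X=X(\nu,\sigma)=\bigoplus_{w\in W^\nu}t_w\otimes\sigma$. By~\eqref{eq:tri}, the filtration by the length of $w$ is $S$-stable, and the piece indexed by $w$ has the weights $w\lambda$, for $\lambda$ a weight of $\sigma$. So $X\in\cO(\bH)$. By Lemma~\ref{lemm:convex}(ii), all weights of $X$ satisfy $d\ge d(\sigma)$, and $1\otimes\sigma$ is the sum of the weight spaces with $d=d(\sigma)$.

The subspace $1\otimes\sigma$ is simple over $\bH_\nu$ and generates $X$. A proper submodule therefore meets it trivially, so all its weights satisfy $d>d(\sigma)$. The sum of all proper submodules has the same property and is proper. This proves (i) and (ii).

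By (ii), we recover $\nu$ from $\bL(\nu,\sigma)$ as $\pr(\lambda)$, for any weight $\lambda$ at which $d$ is minimal. We then recover $\sigma$ as well. So the map in (iii) is injective.

Let $L\in\cO(\bH)$ be simple. The real parts of its weights lie in one $W$-orbit, which has finitely many points in any bounded set. As $\bar A_0$ is bounded, $d$ attains its minimum at some weight $\lambda$. Put $\nu=\pr(\lambda)$. The space $\bigoplus_{\mu\in W_\nu\lambda}L_\mu$ is a non-zero finite-dimensional $\bH_\nu$-module; choose a simple submodule $\sigma$. For each weight $\mu$ of $\sigma$,
\[
d(\mu)\le|\re\mu-\nu|=|\re\lambda-\nu|=d(\lambda)\le d(\mu).
\]
Hence $\pr(\mu)=\nu$, and $(\nu,\sigma)$ is a Langlands datum. The inclusion $\sigma\subset L$ induces a surjection $X(\nu,\sigma)\to L$. This proves (iii).

Finally, $\bL(\nu,\sigma)$ occurs once in $X(\nu,\sigma)$, and every other composition factor $\bL(\nu',\sigma')$ has $d(\sigma')>d(\sigma)$. Each block has finite length and finitely many simple objects by \S\ref{sec:simple}, so (iv) follows.
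\end{proof}

\subsection{Counting the simple modules}
Consider a graded affine Hecke algebra whose polynomial part consists of the functions on the span of the coroots. A finite-dimensional module is called \emph{tempered} if the real parts of its weights are non-positive combinations of simple coroots. We use the following theorem of Solleveld~\cite[Theorem~6.5(c)]{So1}: if the root system is crystallographic and the parameters are real, then the restrictions to the Weyl group of the simple tempered modules with real central character form a $\Q$-basis of its rational representation ring.

\begin{theo}\label{theo:count}
Let $c$ be real and $\nu\in\bar A_0$. As $\bL(\nu,\sigma)$ runs over the simple modules with real weights and first parameter $\nu$, the representations $\sigma|_{W_\nu}$ run over a $\Q$-basis of the rational representation ring of $W_\nu$. In particular there are $\#\Irr W_\nu$ such modules.
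\end{theo}
\begin{proof}
Let $E_\nu$ be the common zero set of $J_\nu$, and let $\fa_\nu$ be the span of the coroots of $J_\nu$. The orthogonal decomposition $E=E_\nu\times\fa_\nu$ gives $\bH_\nu=\C[E_{\nu,\C}]\otimes\bH_\nu^{\mathrm{ss}}$. The first factor is central, and the second is the graded affine Hecke algebra of the finite root system with base $J_\nu$. A simple module is thus of the form $\sigma=\C_\zeta\otimes\sigma_0$, with $\zeta\in E_{\nu,\C}$ and $\sigma_0$ simple.

By Lemma~\ref{lemm:convex}(i), the pair $(\nu,\sigma)$ is a Langlands datum if and only if $\re\zeta=\nu$ and $\sigma_0$ is tempered. The weights of $\bL(\nu,\sigma)$ are real if and only if $\zeta=\nu$ and $\sigma_0$ has real central character. The result follows from Theorem~\ref{theo:langlands}(iii) and Solleveld's theorem.
\end{proof}

Thus, for every real $c$, the simple modules with real weights are in bijection over $\bar A_0$ with the extended quotient $\bigsqcup_{\nu\in\bar A_0}\Irr W_\nu$. The basis in Theorem~\ref{theo:count} is canonical, but we do not single out a canonical bijection.

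\section{Comparison with $\Z/m$-graded Lie algebras}\label{sec:compare}

We locate the modules of~\cite{Liu1} in the Langlands classification. We assume that the grading is inner and use the notation of that article, with $\varepsilon=\eta/|\eta|$.

There is an apartment $\mathbb A$, with the Killing metric and a point $\bx$. A point $y\in\mathbb A$ defines a spiral $\mathfrak p^y_*$. Its part $\mathfrak p^y_\eta\subset\fg_{\underline\eta}$ is the sum of the weight spaces of weight at least $|\eta|$ for the cocharacter $\mu_y=m\varepsilon(\bx-y)$. A cuspidal datum $\xi$, with Lie algebra $\mathfrak m_*$, defines an affine subspace $\mathbb E^M$. Let $\bx^M$ be the orthogonal projection of $\bx$ onto it.

Each alcove $A$ of $\mathbb E^M$ gives a complex $\bI^A$ supported in $G_{\underline0}\cdot\mathfrak p^A_\eta$, and an isometry $\iota_A:\mathbb E^M\to E$ taking $A$ to $A_0$. By~\cite[\S9]{Liu1}, each sheaf $\IC(\chi)$ of the series $\xi$, on the orbit of $z$, gives a simple module $\bL_{z,\chi}$. Its weights are the points $\iota_A(\bx^M)$ for which $\IC(\chi)$ occurs in $\bI^A$. It is a module over some $\bH_c$, by \S\ref{subsec:normal}.

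\begin{prop}\label{prop:compare}
Let $(z,h,f)$ be a graded $\mathfrak{sl}_2$-triple. After conjugation by $G_{\underline0}$, the point $y=\bx-(\eta/2m)h$ lies in the closure of an alcove $A\subset\mathbb E^M$ such that $\IC(\chi)$ occurs in $\bI^A$. The Langlands datum $(\nu,\sigma)$ of $\bL_{z,\chi}$ then satisfies
\[
\nu=\iota_A(y),\qquad d(\sigma)^2=(\eta/2m)^2|h|^2-|\bx-\bx^M|^2 .
\]
\end{prop}
\begin{proof}
Consider the spiral attached to the cocharacter $(|\eta|/2)h$, with its splitting $\mathfrak l_*$. By~\cite[\S2.9, \S7]{LY1}, $\IC(\chi)$ occurs in the induction along this spiral of a simple perverse sheaf on $\mathfrak l_\eta$. That sheaf occurs in a graded parabolic induction from a cuspidal datum of $\mathfrak l_*$, by~\cite[1.5(a)]{LY1}. By transitivity of induction and the block decomposition~\cite[4.2, Theorem~0.6]{LY1}, this datum is conjugate to $\xi$, and we may assume that it is $\xi$.

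Now $h$ centralises $\mathfrak l_0\supset\mathfrak m_0$, so it lies in the fixed Cartan subalgebra. Thus $y\in\mathbb A$ is defined, and $\mu_y=(|\eta|/2)h$. The composite induction is along a spiral which has splitting $\mathfrak m_*$ and is contained in $\mathfrak p^y_*$. By the dictionary between spirals and facets~\cite[\S4]{Liu1}, it is $\mathfrak p^A_*$ for an alcove $A\subset\mathbb E^M$ with $y\in\bar A$. This proves the first claim.

Suppose that $\IC(\chi)$ occurs in $\bI^{A'}$, and let $y'$ be the point of $\bar A'$ nearest to $\bx^M$. A conjugate of $z$ lies in $\mathfrak p^{A'}_\eta\subset\mathfrak p^{y'}_\eta$. Among the rational cocharacters for which a conjugate of $z$ has only weights $\ge1$, the cocharacter $h/2$ has minimal norm~\cite[\S2]{Pr}. Hence $|\mu_{y'}|\ge|\mu_y|$, that is, $|\bx-y'|\ge|\bx-y|$. By Pythagoras' theorem,
\[
d(\iota_{A'}(\bx^M))=|\bx^M-y'|\ge|\bx^M-y| .
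\]
For $A'=A$, this shows that $y$ is the point of $\bar A$ nearest to $\bx^M$. For general $A'$, it then shows that $d$ is minimal at the weight $\iota_A(\bx^M)$. Both formulas follow from Theorem~\ref{theo:langlands}(ii).
\end{proof}

\section{Example: type $\tilde G_2$}\label{sec:example}

Let $\alpha_1$ be the long and $\alpha_2$ the short simple root of $G_2$, so that $\alpha_0=1-2\alpha_1-3\alpha_2$. Fix an irrational $\kappa\in(0,1/3)$.

\subsection{A block with seven simple modules}
Put $c=-\kappa$ on long roots and $c=\kappa-1/3$ on short roots. The ratio is irrational, so this parameter is not covered by~\cite{Liu1}. Define $x$ by $\alpha_1(x)=\kappa$ and $\alpha_2(x)=1/3-\kappa$. The positive long roots of $R_0$ take the values $\kappa,\,1-2\kappa,\,1-\kappa$ at $x$. The positive short roots take the values $1/3-\kappa,\,1/3,\,2/3-\kappa$. Hence $R_x=\emptyset$ and $\Omega=-\Delta$.

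We get $G=T$, $V=\mathbf k^\Delta$, and $V^{\nil}$ is the union of the three coordinate planes. The complex $\bI_A$ is the constant sheaf on $\mathbf k^{J(A)}$, where $J(A)=\{\alpha\in\Delta\;;\;\alpha(A)<0\}$. The sets $J(A)$ are exactly the seven proper subsets $J\subsetneq\Delta$; one obtains $J$ from the alcove $w_JA_0$, where $w_J$ is the longest element of $W_J$. By Theorem~\ref{theo:sheaves}, there are seven simple modules $\bL_J$. The weights of $\bL_J$ are the $\lambda_A$ with $J(A)=J$, each with multiplicity one.

Let $\nu_J$ be the orthogonal projection of $x$ onto the zero set of $J$. Since $x\in A_0$, the vector $x-\nu_J$ is a positive combination of the coroots of $J$. So $\nu_J$ lies in the facet of $\bar A_0$ of type $J$, and it is the point nearest to $x$ in the region where all roots of $J$ are $\le0$. That region contains every alcove $A$ with $J(A)=J$. Hence $\bL_J=\bL(\nu_J,\sigma_J)$, where $\sigma_J$ is one-dimensional of weight $w_Jx$.

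\subsection{The role of the characteristic}
Now let $c=-\kappa$ on long roots and $c=-\kappa'$ on short roots, with $\kappa'>0$ and $1,\kappa,\kappa'$ linearly independent over $\Q$. Take $\alpha_1(x)=-\kappa$ and $\alpha_2(x)=0$. Then $R_x=\{\pm\alpha_2\}$ and $\Omega=\{\alpha_1,\alpha_1+3\alpha_2\}$. The root subgroup $\mathrm{SL}_2$ of $G$ must act on $V$ with weights $\pm3$ and without the weights $\pm1$. So there is no model in characteristic $0$. In characteristic $3$, the model is the Frobenius twist of the standard representation.

\end{document}
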